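# Sharp Dirac and van der Waerden theorems for high-dimensional permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many entries can be forbidden on each line of an $[n]^{d+1}$ array before it stops containing a $d$-dimensional permutation? We show that for every $d$ the answer is $(2^{-d}+o(1))n$. For Latin squares this determines the optimal constant in Häggkvist's problem on avoidable arrays: it is $1/4$. The same number governs the high-dimensional van der Waerden problem raised by Linial and Luria. A multi-stochastic array whose entries are at most $1/((1-2^{-d}+\varepsilon)n)$ has $d$-permanent at least
$$e^{-(d+o(1))n^d},$$
which is the value for the uniform array. For $d\ge2$ the permanent can vanish once $+\varepsilon$ is replaced by $-\varepsilon$. Our main tools are an absorber built from octahedra and an $L^1$ inequality for sums of functions that each omit one variable.

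## 1. Introduction

Two classical facts bound the permanent of a matrix from below. By Hall's theorem, a 0-1 matrix with at least $n/2$ ones in every row and column has a positive permanent. By the theorem of Egorychev and Falikman, conjectured by van der Waerden, a doubly stochastic matrix has permanent at least $n!/n^n=e^{-(1+o(1))n}$. We look for the counterparts of these facts in higher dimensions.

**Definition 1.1.**
1. A *line* of $[n]^{d+1}$ is obtained by fixing all coordinates but one. A *$d$-permutation* is a set of cells that meets every line exactly once.
2. The *$d$-permanent* of an array $W$ is $\mathrm{Per}_d(W)=\sum_P\prod_{x\in P}W(x)$, where $P$ runs over all $d$-permutations.
3. $W$ is *multi-stochastic* if it is nonnegative and all its line sums are $1$.

A $2$-permutation is a Latin square. Throughout, $d$ and $\varepsilon>0$ are fixed and $n$ is large. Linial and Luria [LL] proved a Brègman-type inequality which has the following special case.

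**Theorem 1.2 ([LL]).** *If a 0-1 array $A$ has exactly $r$ ones in every line, then $\mathrm{Per}_d(A)\le((1+o(1))r/e^d)^{n^d}$ as $r\to\infty$.*

They conjectured that this is tight for the all-ones array, and Keevash [K1] proved it. They also asked for a high-dimensional van der Waerden theorem, and observed that the obvious statement is false, since some multi-stochastic arrays have permanent zero. We find how far from uniform such an array must be.

**Theorem 1.3.**
1. *For $d\ge1$, every multi-stochastic $W$ whose entries are at most $\frac1{(1-2^{-d}+\varepsilon)n}$ satisfies $\mathrm{Per}_d(W)\ge e^{-(d+o(1))n^d}$.*
2. *For $d\ge2$, there is a multi-stochastic $W$ with entries at most $\frac{1+O(1/n)}{(1-2^{-d})n}$ and $\mathrm{Per}_d(W)=0$.*

Applying part 1 to $A/r$ shows that Theorem 1.2 is tight for *every* array with $r\ge(1-2^{-d}+\varepsilon)n$. The case $r=n$ is Keevash's theorem, which we do not use.

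Our second result assumes no regularity at all.

**Theorem 1.4.** *Let $d\geq1$.*
1. *If a 0-1 array $A$ has at least $(1-2^{-d}+\varepsilon)n$ ones in every line, then*
$$\mathrm{Per}_d(A)\ge\left(\frac n{4e^d}\right)^{n^d}.$$
2. *There is a 0-1 array $A$ with at least $(1-2^{-d})n-2$ ones in every line and $\mathrm{Per}_d(A)=0$.*

For $d=2$ this is Häggkvist's problem [Hä]. He conjectured that there is a $\beta>0$ such that any set with at most $\beta n$ cells on each line is avoided by some Latin square. Andrén, Casselgren and Öhman [ACÖ] completed the proof, with a very small $\beta$. An example of Pebody (see [CÖ]) shows that $\beta\le1/3$, and $1/3$ has been suggested as the truth. By Theorem 1.4 the supremum of the valid $\beta$ is $1/4$.

For $d=3$ a small constant was obtained in [CMP] when $n$ is a power of two, and the general machinery of [K1] applies to sufficiently dense arrays in any dimension. To our knowledge the sharp constant was not known for any $d\ge2$. The corresponding question for Steiner triple systems was studied by Lee [Le], who proved that codegree $0.88n$ suffices and conjectured, on the basis of a parity obstruction, that the threshold is $3n/4$.

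Both lower bounds are derived from the following statement. We identify a 0-1 array with its set of ones, and call it *$\varepsilon$-dense* if it has at least $(1-2^{-d}+\varepsilon)n$ ones in every line.

**Theorem 1.5.** *Fix $C,\eta>0$. Let $W$ be multi-stochastic with entries at most $C/n$, and suppose that $A=\{x:W(x)\ge\eta/n\}$ is $\varepsilon$-dense. Then $\mathrm{Per}_d(W)\ge e^{-(d+o(1))n^d}$.*

Theorem 1.3(1) follows by taking $\eta=\varepsilon/2$. The entries below $\eta/n$ contribute at most $\eta$ to a line sum, so the remaining entries form an $(\varepsilon/2)$-dense array.

The examples come from parity. Write a cell as $x=(x_0,\dots,x_d)$ with $x_i\in V_i$, where the *classes* $V_i$ are disjoint copies of $[n]$. Call a function *separable* if it has the form $\sum_{i=0}^d\phi_i$, where $\phi_i$ does not depend on $x_i$. We use the zero-sum array over $\Gamma=\mathbb F_2^d$, which Wagner and Wild used to bound the coboundary expansion of complete multipartite complexes (see [W]).

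*Proof of Theorem 1.4(2).* Given labels $\lambda:\bigcup V_i\to\Gamma$, let $B=\{x:\sum_i\lambda(x_i)=0\}$. Modulo 2, the indicator of $B$ is
$$\prod_{k=1}^d\Big(1+\sum_{i=0}^d\lambda(x_i)_k\Big).$$
Every term of the expansion omits one of the $d+1$ coordinates, so this function is separable. Hence the parity of $|P\cap B|$ is the same for all $d$-permutations $P$.

Start with labels that are distributed as evenly as possible in each class. Fix a $d$-permutation $P$ and elements $v_j\in V_j$ for $1\le j\le d$. For $J\subseteq[d]$, add the $j$-th unit vector to the label of $v_j$ for each $j\in J$, and let $B_J$ be the resulting set. A cell that misses some $v_j$ belongs to an even number of the sets $B_J$. The unique cell of $P$ that contains all the $v_j$ belongs to exactly one. So some $|P\cap B_J|$ is odd, and every $d$-permutation meets this $B_J$. It has at most $\lceil n/2^d\rceil+1$ cells on each line. Let $A$ be its complement. ∎

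*Proof of Theorem 1.3(2).* Keep the labels that define this $B_J$, and let $T\subset\Gamma^{d+1}$ be the set of tuples with sum zero.

A real separable function $F$ supported on $T$ is zero. Indeed, $\hat F(\xi_0,\dots,\xi_d)$ vanishes when all $\xi_i\neq0$, and it is unchanged when one vector is added to all the $\xi_i$. Since $2^d>d+1$, we can add a vector that makes them all nonzero. By duality, every real array on $\Gamma^{d+1}$ has the same line sums as some array that vanishes on $T$, and the latter may be chosen to depend linearly on the former.

Let $\mu$ be the distribution of the label tuple $\lambda(x)$ of a random cell. It is within $O(1/n)$ of the uniform distribution, which has the same line sums as the uniform distribution $\nu_0$ on the complement of $T$. So some $\nu=\nu_0+O(1/n)$ vanishes on $T$ and has the line sums of $\mu$. The array $W(x)=\nu(\lambda(x))/(n\mu(\lambda(x)))$ is multi-stochastic, obeys the required bound, and vanishes on $B_J$. ∎

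In Section 2 we construct an absorber. In Section 3 we use it to prove Theorem 1.5. In Section 4 we show that every $\varepsilon$-dense array supports a suitable multi-stochastic array, which gives Theorem 1.4(1).

## 2. Absorbing a sparse set of lines

The plan of this section follows Keevash [K2] and Delcourt and Postle [DP]. We first solve the problem over the integers using a sparse family of cells, and then remove the signs by local exchanges. Those papers treat non-partite designs, so we need our own integer solution. We also need exchanges that work down to density $1-2^{-d}$.

### 2.1 Octahedra – Some basics

A *face* is a set with at most one vertex in each class. Cells are faces of size $d+1$. From now on we name a line by its $d$ fixed coordinates, so lines are faces of size $d$, and each cell contains $d+1$ lines. Faces of size $d-1$ are *planes*.

The *degree* of a face in a family is the number of members that contain it, counted with multiplicity. The *plane degree* of a family is the largest degree of a plane. The notation $\tilde O$ hides powers of $\log n$.

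For a function $\Phi$ on cells, put $\partial\Phi(\ell)=\sum_{x\supset\ell}\Phi(x)$. We identify sets with their indicator functions, so a $d$-permutation is a set $P$ with $\partial P=1$. A function $L$ on lines is *balanced* if
$$\sum_{v\in V_i}L(q\cup v)=\sum_{v\in V_j}L(q\cup v)\tag{1}$$
for every plane $q$, where $V_i,V_j$ are the two classes that $q$ misses. Every $\partial\Phi$ is balanced, and so is the constant $1$.

For cells $x,y$, let $x^S$ be obtained from $x$ by substituting $y_i$ for $x_i$ for each $i\in S$. If $x$ and $y$ are disjoint, the *octahedron* $O(x,y)=\sum_S(-1)^{|S|}x^S$ satisfies $\partial O(x,y)=0$. Each of its lines lies in one positive and one negative cell.

A *root* is either a signed cell $\pm x$, or a difference $x-x'$ of two cells that differ only in one class $V_i$. An *octahedron on the root* is an octahedron $O(x,y)$, with $y_i=x_i'$ in the second case. Its vertices outside the root are *fresh*, and so are its cells and lines that contain a fresh vertex.

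To *exchange* a root is to replace $\pm x$ by $\pm(x-O(x,y))$, or $x-x'$ by $x-x'-O(x,y)$. This gives a sign to every fresh cell and does not change $\partial$. The following facts are immediate.

- A fresh line lies in one positive and one negative fresh cell.
- A fresh cell contains at most one line that is not fresh.
- The common line of $x$ and $x'$ lies in no fresh cell. Every other line of a root cell lies in exactly one fresh cell, which has the sign of that root cell.

Suppose that $A$ is $\varepsilon$-dense and that we choose the fresh vertices one at a time. Each new vertex completes at most $2^d$ cells. Each of these cells falls outside $A$ for at most $(2^{-d}-\varepsilon)n$ choices of the vertex. Hence

$$\text{at each step, at least } 2\varepsilon n-1 \text{ choices keep all fresh cells in } A.\tag{2}$$

**Lemma 2.1.** *Let $A$ be $\varepsilon$-dense and $\sqrt n\le\Delta\le n/\log n$. Suppose we are given a multiset of roots and a set $Z$ of lines, where the root cells and $Z$ both have plane degree at most $\Delta$. Then we can choose an octahedron on each root so that all fresh cells lie in $A$, all fresh lines are distinct and lie outside $Z$, and the cells of the octahedra have plane degree $O(\Delta)$.*

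*Proof.* Treat the roots in turn, choosing each fresh vertex uniformly among the legal options. Stop if some plane is a face of more than $K\Delta$ of the chosen octahedra, where $K$ is a large constant. Until then the forbidden lines have plane degree $o(n)$, so by (2) there are at least $\varepsilon n$ options at each step.

Fix a plane $q$ and a subset $g\subseteq q$ with $|q\setminus g|=j$. There are $O(\Delta n^j)$ roots with a cell that contains $g$. For each of them, the conditional probability that all vertices of $q\setminus g$ are chosen as fresh vertices is at most $(\varepsilon n)^{-j}$. So the conditional probabilities that the successive octahedra contain $q$ sum to at most $K\Delta/2$, if $K$ is large enough. By Chernoff's bound for adapted indicators and a union bound over $q$, with high probability we never stop. ∎

### 2.2 Integer solutions

In this subsection the classes may have any size, and we allow $d=0$. In that case the only line is the empty face and every function is balanced.

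For a vertex $a$, write $L^a(g)=L(g\cup a)$. If $L$ is balanced, then $L^a$ is balanced in dimension $d-1$. For $a,b$ in one class and a function $\Psi$ on the cells of the other classes, $(a-b)\otimes\Psi$ denotes the function with value $\Psi(Q)$ at $Q\cup a$ and $-\Psi(Q)$ at $Q\cup b$. Its line sums vanish on the lines that miss the class of $a$.

**Lemma 2.2.** *Let every class be a copy of $\mathbb F_2^k$, where $k\ge2$. For $z\in\mathbb F_2^k$, let $\mathcal H_z$ be the set of cells for which $z+x_0+\dots+x_d$ has Hamming weight at most $d$. Every balanced integer function $L$ equals $\partial\Phi$ for an integer function $\Phi$ supported on $\mathcal H_z$, with $\|\Phi\|_\infty\le k^{O(1)}\|L\|_\infty$.*

Note that each line lies in at most $(k+1)^d$ cells of $\mathcal H_z$.

*Proof.* We use induction on $d$, the case $d=0$ being trivial. By translation we may take $z=0$.

On each line $\ell$ that misses $V_0$, put the value $L(\ell)$ on the cell with sum zero, and subtract the resulting line sums from $L$. This at most doubles $\|L\|_\infty$, and now $L$ vanishes on the lines that miss $V_0$. Let $\Lambda$ be the group of balanced integer functions in dimension $d-1$. We have $L^a\in\Lambda$ for $a\in V_0$, and (1) gives $\sum_aL^a=0$.

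View $V_0$ as the $k$-cube graph. We seek a small $\Lambda$-valued flow whose net outflow at each $a$ is $L^a$. Let $M_t(a)$ be the average of $L^{a'}$ over all $a'$ that agree with $a$ outside the first $t$ bits. Then $f(a,a+e_t)=M_{t-1}(a)-M_t(a)$ is a flow with the right outflows. Its values lie in the real span $\Lambda_{\mathbb R}$ and have norm at most $\|L\|_\infty$.

Routing along a spanning tree gives a $\Lambda$-valued flow $f'$ with the same outflows. The circulation $f'-f$ is a combination of the 4-cycles of the cube, with coefficients in $\Lambda_{\mathbb R}$. By induction, $\Lambda$ is generated by the functions $\partial x$, with $x$ in the $(d-1)$-dimensional $\mathcal H_0$. Rounding the coefficients of these generators shows that every element of $\Lambda_{\mathbb R}$ is within $(k+1)^{d-1}$ of $\Lambda$.

Round the coefficient of each 4-cycle to $\Lambda$ in this way, and subtract the rounded circulation from $f'$. Each edge lies in $k-1$ of the 4-cycles. So we obtain a $\Lambda$-valued flow $f''$ with the right outflows and with values of norm at most $\|L\|_\infty+k(k+1)^{d-1}$. This is at most $k^{O(1)}\|L\|_\infty$ unless $L=0$, when there is nothing to prove.

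Orient the edges arbitrarily. For each edge $ab$, use induction to write $f''(a,b)=\partial\Psi^{ab}$, with $\Psi^{ab}$ supported on the $(d-1)$-dimensional $\mathcal H_a$. Then $\Phi=\sum_{ab}(a-b)\otimes\Psi^{ab}$ is as required. ∎

We next fold a sparse set of lines into a smaller array, to which Lemma 2.2 applies.

**Lemma 2.3.** *For every $d\ge0$ and $0<\delta<1$ there is a $\gamma>0$ with the following property. Let $X$ be a set of lines of plane degree at most $n^{1-\delta}$, on classes of size at most $n$. After adding new vertices to the classes, we can find a set $\mathcal Q$ of cells such that:*

- *(a) Every cell of $\mathcal Q$ has a new vertex, and each of its lines that has no new vertex belongs to $X$.*
- *(b) Every line has degree $\tilde O(1)$ in $\mathcal Q$, and every face of size $j<d$ has degree at most $n^{d-j-\gamma}$.*
- *(c) Every balanced integer function $L$ supported on $X$ equals $\partial\Phi$ for an integer function $\Phi$ supported on $\mathcal Q$, with $\|\Phi\|_\infty=\tilde O(\|L\|_\infty)$.*

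*Proof.* For $d=0$, take a single new vertex if $X\neq\emptyset$, and take $\mathcal Q=\emptyset$ otherwise. For $d\ge1$, let $\gamma'$ be the constant for $d-1$ and $\delta/2$. Put $\zeta=\min(\gamma',\delta)/(4d+4)$, and choose $k$ with $n^{1-\zeta}\le2^k<2n^{1-\zeta}$. Add a new copy $U_i$ of $\mathbb F_2^k$ to each class.

For $i=0,\dots,d$ in turn, choose a uniformly random map $\pi_i:V_i\to U_i$. Put $X_0=X$ and $X_{i+1}=\pi_i(X_i)$, where $\pi_i$ fixes the other classes. By Chernoff's bound we may assume that all fibres have size at most $2n^\zeta$. Each step then multiplies the plane degree by at most $2n^\zeta$, so every $X_i$ has plane degree at most $n^{1-\delta/2}\le2^k$. By Chernoff's bound again, we may assume that each line of $X_{i+1}$ has at most $\log^2n$ preimages in $X_i$.

For $a\in V_i$, apply the induction hypothesis to $\{g:g\cup a\in X_i\}$. This gives a family $\mathcal Q^a$, whose new vertices we keep private to $a$. Let
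$$\mathcal Q_i=\{Q\cup a,\ Q\cup\pi_i(a):\ a\in V_i,\ Q\in\mathcal Q^a\}.$$
Let $\mathcal Q$ be the union of the $\mathcal Q_i$ and of the set $\mathcal H_0$ on $U_0,\dots,U_d$.

Suppose that $L$ is balanced and supported on $X_i$. Write $L^a=\partial\Psi^a$ with $\Psi^a$ supported on $\mathcal Q^a$. Then
$$\partial\sum_{a\in V_i}(a-\pi_i(a))\otimes\Psi^a=L-\pi_iL,$$
where $\pi_iL$ is the push-forward of $L$. It is balanced, is supported on $X_{i+1}$, and has norm $\tilde O(\|L\|_\infty)$. After $d+1$ such steps, Lemma 2.2 applies. This proves (c).

Every cell of $\mathcal Q_i$ has a private vertex. Any of its lines with no private vertex lies in $X_i\cup X_{i+1}$, and lies in $X$ if it also avoids $U_0,\dots,U_d$. This proves (a).

For (b), consider first $\mathcal Q_i$. A line with a private vertex arises from one $a$, and any other line arises from at most $\log^2n$ values of $a$. So lines have degree $\tilde O(1)$. For a face $g$ of size $j<d$ there are three cases.

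- If $g$ meets $V_i\cup U_i$, it arises from at most $2n^\zeta$ values of $a$, and its degree is at most $2n^{\zeta}n^{d-j-\gamma'}$.
- If it does not and $j\le d-2$, its degree is at most $2n\cdot n^{d-1-j-\gamma'}$.
- If it does not and $j=d-1$, then by (a) it arises from one $a$, or only from those $a$ with $g\cup a\in X_i$. Its degree is $\tilde O(n^{1-\delta/2})$.

In $\mathcal H_0$ a face of size $j\le d$ has degree $\tilde O(2^{k(d-j)})$. So (b) holds with $\gamma=\zeta/2$. ∎

**Corollary 2.4.** *For $d\geq1$ and $0<\delta<1$ there is a $\gamma>0$ with the following property. If $X$ is a set of lines of $[n]^{d+1}$ of plane degree at most $n^{1-\delta}$, then there is a multiset $\mathcal Q$ of signed cells of $[n]^{d+1}$ such that:*

- *Every line has degree $\tilde O(1)$ in $\mathcal Q$, and every plane has degree $\tilde O(n^{1-\gamma})$.*
- *Every balanced set $L\subseteq X$ equals $\partial\Phi$ for some sub-multiset $\Phi$ of $\mathcal Q$.*

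*Proof.* Take the family of Lemma 2.3, and let $D_j$ be its bound on the degree of faces of size $j\le d$. We may assume $D_{j-1}/n\le D_j$. Map the new vertices of one class independently and uniformly to the old ones.

The increase in the degree of a face of size $j$ is a sum of independent terms in $[0,D_j]$, with mean at most $D_{j-1}/n\le D_j$. So we can choose the map so that all the bounds grow by a factor $O(\log^2n)$. Do this for each class. These maps commute with $\partial$ and fix $L$. Finally, take $\tilde O(1)$ copies of each cell with each sign. ∎

### 2.3 The absorber

**Proposition 2.5.** *For $d\ge1$ and $0<\delta<1$ there is a $\gamma>0$ with the following property. Let $A$ be $\varepsilon$-dense, and let $X$ be a set of lines of plane degree at most $n^{1-\delta}$. Then there is a balanced set $Y$ of lines, disjoint from $X$, such that:*

- *$X\cup Y$ has plane degree at most $n^{1-\gamma}$.*
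- *For every balanced $L\subseteq X$, the lines of $L\cup Y$ are partitioned by some set of cells of $A$.*

*Proof.* Take $\mathcal Q$ and $\gamma$ from Corollary 2.4, decreasing $\gamma$ so that $\gamma\le\min(\delta,1/3)$. Call a line *old* if it belongs to $X$ or to a cell of $\mathcal Q$. We apply Lemma 2.1 in four rounds, each time forbidding the old lines and all lines of earlier rounds.

1. Take each member of $\mathcal Q$ as a root. Call a fresh cell *near* if it contains an old line.
2. Take each near cell as a root. Exactly one fresh cell of its octahedron contains an old line. Call that cell a *terminal*.
3. Take as a root each pair of a positive and a negative terminal that contain the same old line. Call a negative fresh cell *bad* if it contains a line of the negative terminal. That line was fresh in round 2, and so it lies in one positive cell of the octahedron that produced the terminal. Call this cell the *mate* of the bad cell.
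4. Take as a root each bad cell together with its mate.

Since lines have degree $\tilde O(1)$ in $\mathcal Q$, each cell belongs to $\tilde O(1)$ roots. So all plane degrees remain $\tilde O(n^{1-\gamma})$, and Lemma 2.1 does apply in each round.

Let $\mathcal N$ be the set of negative fresh cells that are not near, terminal or bad. None of them contains an old line, and none belongs to a root. We claim that no two of them share a line.

Consider a fresh line $\ell$ and the negative cell $b$ that contains it in its own octahedron. A later negative cell can contain $\ell$ only if its root has a negative cell that contains $\ell$.

- If $b\in\mathcal N$, there is no such later cell.
- If $b$ is near or bad, it belongs to exactly one root. This produces one further negative cell containing $\ell$, and that cell belongs to no root.
- If $b$ is a terminal, the negative cells of round 3 that contain $\ell$ are bad. In round 4, $\ell$ is the common line of their roots, so it lies in no further fresh cell.

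This proves the claim. Hence $Y=\partial\mathcal N$ is a balanced set of lines disjoint from $X$. The bound on plane degrees holds after halving $\gamma$.

Now let $L\subseteq X$ be balanced, and write $L=\partial\Phi$ with $\Phi\subseteq\mathcal Q$. Exchange every member of $\Phi$, and then every near cell that appears. The signed number of terminals now present on an old line $\ell$ is $L(\ell)\ge0$. So we can pair each negative terminal with a different positive terminal on the same old line, and exchange these pairs.

The mate of each bad cell that appears is present, because it was created together with the corresponding negative terminal. These mates are distinct: each negative terminal is used once, and its different lines have different mates. Exchange each bad cell together with its mate.

We have reached $L=\partial\Phi^+-\partial\Phi^-$, where $\Phi^+$ is a set of cells of $A$ and $\Phi^-\subseteq\mathcal N$. Therefore
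$$L+Y=\partial\big(\Phi^++(\mathcal N\setminus\Phi^-)\big).$$
The left side takes only the values $0$ and $1$, so the cells on the right partition $L\cup Y$. ∎

## 3. The multi-stochastic case

### 3.1 An informal discussion

Put $N=n^d$. We build a $d$-permutation one cell at a time, choosing among the available cells with probability proportional to $W$. When a fraction $p$ of the lines is uncovered, the available weight should be about $Np^{d+1}$. The product of these totals, divided by the $N!$ orders in which a permutation can be built, is about
$$\exp\Big(dN\int_0^1\log p\,dp\Big)=e^{-dN}.$$

The process cannot be run to the end. So we set aside a random set $X$ of lines and its absorber $Y$. The lines that the process misses are covered with the help of $X$, and $Y$ absorbs what remains of $X$. Removing $Y$ disturbs the line sums of $W$ more than the process can tolerate, so we repair them first. This is the regularity boost of Glock, Kühn, Lo and Osthus [GKLO].

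We use two standard results.

- **Freedman's inequality [F].** A martingale with increments of size at most $b$ and total conditional variance at most $v$ ever moves by $t$ or more with probability at most $2\exp(-t^2/(2v+2bt))$.
- **Haxell's theorem [Hx].** If the vertices of a graph of maximum degree at most $D$ are partitioned into parts of size at least $2D$, then some independent set meets every part.

### 3.2 In detail

We prove Theorem 1.5. Put $K=36d$, $c=1/(8K)$ and $\delta=c/(2d)$.

**Step 1: The reserve.** Include each line in $X$ independently with probability $n^{-\delta}/4$. Two cells through a line share no other line. So by Chernoff's bound we can fix $X$ with the following properties.

- Its plane degree is at most $n^{1-\delta}$.
- For $L=X$, the two sides of (1) differ by at most $n^{2/3}$ at every plane.
- Every line lies in $\Omega(n^{1-c/2})$ cells of $A$ whose other $d$ lines belong to $X$.

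Take $Y$ and $\gamma\le1/3$ from Proposition 2.5. Let $G$ be the set of lines outside $X\cup Y$, and call a cell *free* if all its lines are in $G$. Each line of $G$ lies in at most $dn^{1-\gamma}$ cells that are not free.

**Step 2: Repairing the line sums.**

**Claim 3.1.** *There is an array $W'$, supported on the free cells, such that $0\le W'\le(1+o(1))W$ and $\partial W'=1+O(n^{-1/3})$ on $G$.*

*Proof.* Start with the restriction $W'$ of $W$ to the free cells. Its defect $D=1_G-\partial W'$ is supported on $G$, and $\|D\|_\infty=O(n^{-\gamma})$.

Let $E_i$ denote averaging over the coordinate $x_i$, and put $D_i(x)=D(x\setminus x_i)$. Since $D+X$ is balanced, $|E_jD_i-E_iD_j|\le n^{-1/3}$. Define
$$u=\frac1n\sum_{i=0}^d\ \prod_{l<i}(1-E_l)\,D_i .$$
The terms with $i>j$ are annihilated by $E_j$. Therefore
$$nE_ju=\Big(\sum_{i<j}\prod_{l<i}(1-E_l)E_i+\prod_{l<j}(1-E_l)\Big)D_j+O(n^{-1/3})=D_j+O(n^{-1/3}).$$
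Thus $\partial u=D+O(n^{-1/3})$ and $\|u\|_\infty=O(\|D\|_\infty/n)$.

Replace each cell $x$ in $u$ by the average of $x-O(x,y)$ over all $y$ for which the fresh cells lie in $A$. By (2) there are at least $(\varepsilon n)^{d+1}$ such $y$. A given cell equals $x^S$ for at most $2^{d+1}n^{d+1}$ triples $(x,y,S)$. So the new $u$ is supported on $A$, has the same line sums, and is still $O(\|D\|_\infty/n)$.

Add to $W'$ the restriction of $u$ to the free cells. The new defect has norm $O(n^{-\gamma}\|D\|_\infty+n^{-1/3})$. After $\lceil1/\gamma\rceil$ repetitions it is $O(n^{-1/3})$. Only entries in $A$ have been adjusted, each by $O(n^{-1-\gamma})$, and $W\ge\eta/n$ there. ∎

**Step 3: The random process.** Write $|G|=(d+1)N'$, so that $N'=(1-O(n^{-\gamma}))N$. At each step, choose a free cell all of whose lines are uncovered, with probability proportional to $W'$. After $s$ steps, the uncovered fraction of $G$ is $p_s=1-s/N'$. We run for $M=\lfloor(1-n^{-c})N'\rfloor$ steps.

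We follow two kinds of weighted families, each consisting of pairwise disjoint $k$-sets of lines.

- For a line $\ell\in G$, each free cell $x\supset\ell$ contributes the set of its other $k=d$ lines, with weight $W'(x)$.
- For a plane $q$, each line of $G$ that contains $q$ contributes a singleton ($k=1$), with weight $1/n$.

For such a family, let $S_s$ be the weight of the members that are wholly uncovered after $s$ steps. Note that $S_0\le2$.

**Claim 3.2.** *With probability $1-o(1)$, for all these families and all $s\le M$,*
$$|S_s/p_s^k-S_0|\le\xi_s:=n^{-1/4}p_s^{-K}.$$

*Proof.* Note that $\xi_s\le n^{-1/8}$. Stop the process at the first violation. Before that, writing $p=p_s$ and $\xi=\xi_s$, the available weight through each uncovered line is $(1\pm2\xi)p^d$. So the total available weight is
$$\Omega_s=(1\pm2\xi)N'p^{d+1}.\tag{3}$$
Two lines lie in at most one common cell. Hence a surviving member is hit in the next step with probability
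$$\frac{k(1\pm2\xi)p^d-O(1/n)}{\Omega_s}=(1\pm5\xi)\frac k{N'p}.$$
Since $S_s/p_s^k\le3$, its expected change is at most $18d\xi/(N'p)$ in absolute value. Over the first $s$ steps these changes sum to at most
$$18d\int_{p_s}^1n^{-1/4}p^{-K-1}dp\le\xi_s/2.$$

A cell hits at most $d+1$ members, each of weight $O(1/n)$. So the martingale part of $S_s/p_s^k$ has increments $O(n^{-1+cd})$. Its conditional variance in one step is $O(n^{-1+cd}/(N'p))$, and these sum to $O(n^{-1+cd}\log n)$. By Freedman's inequality it stays below $n^{-1/4}/2$, except with probability $e^{-n^{1/3}}$. A union bound over the families completes the proof. ∎

Call a sequence of $M$ cells *good* if it is a possible run that satisfies these bounds.

**Step 4: Completing a good sequence.** The uncovered lines of $G$ have plane degree $O(n^{1-c})$. For each of them, take as its *options* the cells of $A$ that contain it and whose other lines are in $X$. There are $\Omega(n^{1-c/2})$ options.

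Join two options of different lines if they share a line $e\in X$. An option that contains $e$ is determined by its uncovered line, which shares a plane with $e$. So this graph has maximum degree $O(n^{1-c})$. By Haxell's theorem we can cover the rest of $G$ by options that share no line.

The set $L\subseteq X$ of lines still uncovered equals $1-Y-\partial\Phi$, where $\Phi$ is the set of cells chosen so far. It is therefore balanced, and Proposition 2.5 partitions $L\cup Y$. Thus every good sequence extends to a $d$-permutation by $N-M=o(N/\log n)$ cells of $A$.

**Step 5: Counting.** A sequence $x^{(1)},\dots,x^{(M)}$ occurs with probability $\prod_sW'(x^{(s)})/\Omega_{s-1}$. By Claim 3.2 and (3),
$$\sum_{\text{good}}\ \prod_sW'(x^{(s)})\ \ge\ \frac12\prod_{s<M}(1-2n^{-1/8})N'p_s^{d+1}\ \ge\ N^Ne^{-(d+1)N-o(N)}.$$
Replacing $W'$ by $W$ loses a factor $e^{o(N)}$. So does multiplying by the weights of the added cells, since each is at least $\eta/n$. A $d$-permutation arises from at most $N!$ sequences. Hence
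$$\mathrm{Per}_d(W)\ge\frac{N^N}{N!}\,e^{-(d+1)N-o(N)}=e^{-(d+o(1))N}.$$
This proves Theorem 1.5. ∎

## 4. The permanent of a dense array – A lower bound

It remains to find a multi-stochastic array inside a given $\varepsilon$-dense array. By duality this is a question about separable functions.

In this section expectations and inner products refer to the uniform distribution on cells, and $\|F\|=\mathbb E|F|$. The operators $E_i$ are commuting orthogonal projections, and we write $E_S=\prod_{i\in S}E_i$.

**Theorem 4.1.** *Every real separable function $F$ can be written as $\sum_{i=0}^d\phi_i$, with $\phi_i$ independent of $x_i$, so that*
$$\sum_i\|\phi_i\|\le2^d\|F\|.$$

The usual cone argument for coboundary expansion (see [DK]) gives the constant $2^{d+1}-1$. That would prove Theorem 1.4(1) only with about half as many forbidden cells. To recover the factor of two, we show that the values of a separable function must overlap substantially along lines.

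*Proof.* We use induction on $d$. For $d=0$ the function is constant and there is nothing to prove. Let $d\ge1$ and $m=2^{d-1}$, and denote the least possible $\sum\|\phi_i\|$ by $\mathrm{cost}(F)$.

For $t>0$ put $s_t=1_{F>t}-1_{F<-t}$, so that $F=\int_0^\infty s_t\,dt$. Given $t$ and a direction $i$, let
$$\rho=E_i|s_t|,\qquad\sigma=|E_is_t|.$$
Then $0\le\sigma\le\rho\le1$. Write $[h]_i=\int_0^\infty\mathbb E\,h(\rho,\sigma)\,dt$, and let $[h]$ be the average of $[h]_i$ over $i$. For example, $[\rho]_i=\|F\|$.

*The induction step.* For each fixed $x_i$, the function $F-E_iF$ is separable in the other $d$ variables. Hence $\mathrm{cost}(F)\le\|E_iF\|+m\|F-E_iF\|$. On a line in direction $i$, the mean of $|s_t-E_is_t|$ is $(\rho+\sigma)(1-\sigma)$. Consequently
$$\mathrm{cost}(F)\le[\sigma+m(\rho+\sigma)(1-\sigma)]=(2m+1)\|F\|-[\Theta],$$
where
$$\Theta=(m+1)(\rho-\sigma)+m\sigma(\rho+\sigma).$$
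It suffices to prove that $\|F\|\le[\Theta]$.

*Overlaps.* Let $a\wedge b$ be $\min(|a|,|b|)$ if $ab>0$, and $0$ otherwise. This function is 1-Lipschitz in the maximum norm, and $|a-b|=|a|+|b|-2(a\wedge b)$. Separating positive and negative terms gives
$$\Big|\sum_kz_k\Big|\ge\sum_k|z_k|-\sum_{k\ne l}z_k\wedge(-z_l),\qquad\Big(\sum_kz_k\Big)\wedge\Big(\sum_lz'_l\Big)\le\sum_{k,l}z_k\wedge z'_l,\tag{4}$$
where the double sums run over ordered pairs.

Let $x,y$ be independent random cells. The pair $(x^S,x^{S'})$ is distributed as $(x,x^{S\triangle S'})$. For any function $F$, separable or not,
$$\mathbb E\big(F(x)\wedge\pm F(x^S)\big)=\frac12\int_0^\infty\big(\langle|s_t|,E_S|s_t|\rangle\pm\langle s_t,E_Ss_t\rangle\big)dt.\tag{5}$$

Choose two distinct directions $i,j$, let $J$ be the set of the other $d-1$ directions, and put
$$H=\sum_{S\subseteq J}(-1)^{|S|}F(x^S),\qquad H^i=\sum_{S\subseteq J}(-1)^{|S|}F(x^{S\cup i}).$$
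Define $H^j$ similarly. Once the coordinates in $J$ are fixed, separability gives $H=a(x_i)-b(x_j)$ for some functions $a,b$.

For independent real random variables $a,b$ with independent copies $a',b'$, we have the energy distance inequality
$$2\mathbb E|a-b|-\mathbb E|a-a'|-\mathbb E|b-b'|=2\int\big(\Pr(a>t)-\Pr(b>t)\big)^2dt\ge0.$$
Thus $\mathbb E|H-H^i|+\mathbb E|H-H^j|\le2\mathbb E|H|$, or equivalently
$$\mathbb E|H|\le\mathbb E(H\wedge H^i)+\mathbb E(H\wedge H^j).\tag{6}$$

*The left side of (6).* By (4) and (5),
$$\frac{\mathbb E|H|}m\ge\|F\|-\frac12\int_0^\infty\sum_{\emptyset\ne S\subseteq J}\big(\langle|s_t|,E_S|s_t|\rangle+(-1)^{|S|+1}\langle s_t,E_Ss_t\rangle\big)dt.$$
In the positive semidefinite order we have $E_S\preceq\frac1{|S|}\sum_{l\in S}E_l$, and
$$\sum_{\emptyset\ne S\subseteq J}(-1)^{|S|+1}E_S=1-\prod_{l\in J}(1-E_l)\preceq\sum_{l\in J}E_l.$$
So the average of $\mathbb E|H|/m$ over the choice of $i,j$ is at least
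$$\|F\|-\Big[\frac{m-1}2\rho^2+\frac{d-1}2\sigma^2\Big].\tag{7}$$

*The right side of (6).* Put $\theta=1$ for $d\le2$, $\theta=5/8$ for $d=3$, and $\theta=1/2$ for $d\ge4$. On each line in direction $i$, the levels $t$ with $\rho>\theta$ form an initial interval, whose length we call $\tau$. Let $\tilde F=\mathrm{sign}(F)\max(|F|-\tau,0)$. Then $|F-\tilde F|\le\tau$, and the level functions of $\tilde F$ are $\tilde s_t=s_{t+\tau}$.

The cells $x^S$ and $x^{S\cup i}$ lie on the same line in direction $i$. So replacing $F$ by $\tilde F$ changes $\mathbb E(H\wedge H^i)$ by at most $m\,\mathbb E\tau=m[1_{\rho>\theta}]_i$. After this replacement, (4) and (5) bound $\mathbb E(H\wedge H^i)$ by
$$\frac m2\int_0^\infty\Big(\sum_{S\subseteq J}\langle|\tilde s_t|,E_{S\cup i}|\tilde s_t|\rangle+\Big\langle\tilde s_t,E_i\prod_{l\in J}(1-E_l)\tilde s_t\Big\rangle\Big)dt\le\frac m2\big[(m\rho^2+\sigma^2)1_{\rho\le\theta}\big]_i.$$
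Combining this with (6) and (7) gives
$$\|F\|\le\Big[\frac{m-1}2\rho^2+\frac{d-1}2\sigma^2+\psi\Big],\qquad\psi=\begin{cases}m\rho^2+\sigma^2&\rho\le\theta,\\2&\rho>\theta.\end{cases}$$

*A pointwise comparison.* It remains to check that
$$R=\Theta-\frac{m-1}2\rho^2-\frac{d-1}2\sigma^2-\psi\ge0.$$

Suppose first that $\rho\le\theta$, and put $u=\rho-\sigma\ge0$. Then
$$R=\frac{m-d}2\rho^2+\big(m+1-(3m-d-1)\rho\big)u+\Big(m-\frac{d+1}2\Big)u^2.$$
For $d\le3$ all three terms are nonnegative, by the choice of $\theta$. For $d\ge4$ we have $\rho\le1/2$, and so $R\ge(m-d)(\rho^2/2-\rho u+u^2)\ge0$.

Suppose now that $\rho>\theta$, so that $d\ge3$. The polynomial $R$ increases with $\rho$ on $[0,1]$, so we may evaluate it at $\rho=\theta$. For $d=3$ this gives
$$\frac{69}{128}-\frac52\sigma+3\sigma^2.$$
For $d\ge4$, where $m\ge8$, it gives
$$\frac{3m-11}8-\Big(\frac m2+1\Big)\sigma+\Big(m-\frac{d-1}2\Big)\sigma^2\ge m\Big(\frac15-\frac58\sigma+\frac34\sigma^2\Big).$$
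Both quadratics have negative discriminant, and so they are positive. ∎

*Proof of Theorem 1.4(1).* We may assume $\varepsilon<2^{-d}$. Put
$$\mu=2^{-d}-\varepsilon,\qquad\alpha=\frac{\mu(2^d-1)}2,\qquad\beta=\frac{\mu(2^d+1)}2,\qquad C=\frac1{1-\beta}.$$
Then $C<4$ and $C\alpha=1-2^d\varepsilon C\le1-\varepsilon$.

We claim that there is a function $w$ that vanishes outside $A$, takes values in $[\varepsilon,C]$ on $A$, and has mean $1$ on every line. The last condition says that $w-1$ is orthogonal to all separable functions. By the separation theorem, it therefore suffices to show that every separable $F$ satisfies
$$\mathbb EF\ge\mathbb E\big(1_A(\varepsilon F^+-CF^-)\big).\tag{8}$$

Write $F=\sum\phi_i$ as in Theorem 4.1. The complement of $A$ has density at most $\mu$ on each line, and $\phi_i$ is constant on the lines in direction $i$. Hence
$$\mathbb E(1_{A^c}F^-)\le\mu\sum_i\mathbb E\phi_i^-=\frac\mu2\Big(\sum_i\|\phi_i\|-\mathbb EF\Big)\le\alpha\,\mathbb EF^++\beta\,\mathbb EF^-.$$
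Adding $\mathbb E(1_AF^-)$ to both sides and rearranging gives
$$\mathbb EF^-\le C\,\mathbb E(1_AF^-)+(1-\varepsilon)\mathbb EF^+,$$
which implies (8).

The array $W=w/n$ satisfies the hypotheses of Theorem 1.5 with $\eta=\varepsilon$, and it is supported on $A$. Since $C<4$, for large $n$ we get
$$\mathrm{Per}_d(A)\ge\Big(\frac nC\Big)^{n^d}\mathrm{Per}_d(W)\ge\Big(\frac n{4e^d}\Big)^{n^d}.\qquad∎$$
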